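\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\K}{\mathbf{K}}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sq}{Sq}

\title[Splitting off the top cell]{The Number of Suspensions Needed to Split Off the Top Cell of a Parallelizable Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The top cell of an $(m-1)$-connected closed stably parallelizable $n$-manifold splits off after $n-2m+1$ suspensions. We show that this bound is attained with $n/m$ arbitrarily close to $5$, so that $(3/5-o(1))n$ suspensions can be necessary. The ratio $5$ is optimal when $n-m$ is odd and $H_m$ has no $\Z/2$ summand. As an application, we obtain parallelizable manifolds $M$ for which $M\times\R^k$ has no topological embedding in $\R^{n+k}$ for $k\leq(3/5-o(1))n$. The proof rests on an asymptotically sharp Hopf invariant one theorem for mod $4$ cohomology classes.
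\end{abstract}
\maketitle

\section{Introduction}

A closed manifold of small dimension often becomes a wedge of elementary complexes after one or two suspensions, and such a decomposition gives access to its $K$-groups, cohomotopy sets and gauge groups. So and Theriault \cite{ST} carried this out in dimension $4$; see \cite{LZ,ACS,CS} for dimensions $5$ and $6$. The last step is always the attaching map of the top cell. For the spin $5$-manifolds $M$ that they study, Li and Zhu \cite{LZ} split the top cell off $\Sigma M$ when $H_1(M;\Z)$ has no $2$- or $3$-torsion, and off $\Sigma^2M$ when it has no $2$-torsion. There the spin structure removes the stable part of the attaching map, and the unstable part dies almost at once. We ask how long the unstable part can live in higher dimensions.

The question is cleanest for \emph{$\pi$-manifolds}, that is, closed connected smooth stably parallelizable manifolds, since their top cell splits off stably. For a $\pi$-manifold $M=\overline M\cup_\phi e^n$ put
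\[\sigma(M)=\min\{k\mid\text{there is a map }S^{n+k}\to\Sigma^kM\text{ of degree one}\}.\]
For $k\geq1$ we have $k\geq\sigma(M)$ exactly when $\Sigma^k\phi$ is null-homotopic, or equivalently when $\Sigma^kM\simeq\Sigma^k\overline M\vee S^{n+k}$. If $M$ is $(m-1)$-connected and $n\geq2m$, the Freudenthal theorem gives
\begin{equation}\label{eq:Fr}
\sigma(M)\leq n-2m+1.
\end{equation}

The number $\sigma(M)$ is a lower bound for the codimension of a Euclidean embedding with trivial normal bundle. Conversely, unstable splittings are the input for the homotopy-theoretic construction of embeddings \cite{Browder66,Klein}, and (\ref{eq:Fr}) is the homotopy counterpart of De Sapio's embedding theorem for $\pi$-manifolds \cite{DeSapio}. Hsiang and Szczarba \cite{HS} found parallelizable manifolds whose embedding codimension is at least of order $\log n$; see also \cite{Hsiang}. A conjecture attributed to Hirsch predicts that codimension about $n/2$ always suffices. By (\ref{eq:Fr}), $n/2+1$ suspensions do suffice when $n\leq4m$. We know of no earlier family with $\sigma(M)\geq cn$ for a constant $c>1/2$.

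Our main result gives such a family. Throughout we write
\[j(s)=\lfloor 4s\cdot2^{2s/3}\rfloor .\]
Thus $j(s)=o(2^s)$, and $j(s)+10\leq2^{s-2}$ for $s\geq27$.

\begin{theorem}\label{thm:main}
Let $s\geq27$, let $2^{s-2}+j(s)<m\leq2^s-4$, and put $n=m+2^s-1$. There is a closed $(m-1)$-connected parallelizable smooth $n$-manifold $M$ with $H_m(M;\Z)\cong\Z/4$ and
\[\sigma(M)=n-2m+1.\]
For the smallest allowed $m$, this gives $\sigma(M)=\frac35n-O(n^{2/3}\log n)$.
\end{theorem}

In these examples $n/m$ can be made to tend to $5$. The next theorem explains both this ratio and the power of $2$.

\begin{theorem}\label{thm:conv}
Let $M$ be an $(m-1)$-connected $\pi$-manifold of dimension $n$, where $m\geq1$ and $n-m$ is odd. Suppose that $\sigma(M)=n-2m+1$.
\begin{enumerate}
\item If $n\geq4m+3$, then $n-m+1$ is a power of $2$.
\item If $n\geq5m+31$ and $n\geq2^{27}$, then $H_m(M;\Z)$ has a direct summand $\Z/2$.
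\end{enumerate}
\end{theorem}

Both theorems come from a Hopf invariant one problem. For a space $X$, a class $x\in H^m(X;\F)$ and an integer $q\geq\max\{m,3\}$, the suspension of $x$ to degree $q$ induces a homomorphism
\[\Psi_x\colon\pi^s_{m+q}(X)\longrightarrow\pi^s_{2q}K(\Z/2,q)\cong\Z/2 .\]
This is a functional operation attached to the relation $\Sq^{q+1}x=0$. For $q=m$ it is the construction behind the Kervaire form \cite{Browder69,Brown}. When $q=2^s-1$ and $s\geq 4$, it vanishes on spheres by Adams' theorem \cite{Adams}, whereas Mahowald's construction of the elements $\eta_j$ \cite{Mahowald} makes it non-zero already on $K(\Z/2,1)$; compare also \cite{CJM}. For classes that lift mod $4$ there is a threshold between these two extremes.

\begin{theorem}\label{thm:hopf}
Let $s\geq27$, and let $x$ generate $H^m(K(\Z/4,m);\F)$, where $1\leq m<2^s$. The homomorphism $\Psi_x$ on $\pi^s_{m+2^s-1}K(\Z/4,m)$ is non-zero if $m>2^{s-2}+j(s)$, and zero if $m\leq2^{s-2}-8$.
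\end{theorem}

Theorem \ref{thm:main} has the following geometric consequence.

\begin{corollary}[See Proposition \ref{prop:emb}]\label{cor:emb}
For every $c<3/5$ there are closed parallelizable manifolds $M$ of arbitrarily large dimension $n$ such that, for all $k\leq cn$, the product $M\times\R^k$ is not homeomorphic to an open subset of $\R^{n+k}$.
\end{corollary}

So for embeddings with a product neighbourhood, the codimension $n/2$ is too small by a linear amount, even topologically. We make no claim about embeddings with arbitrary normal bundle, and we do not determine the largest value of $\sigma$ in a given dimension.

The main new tool is Proposition \ref{prop:alg}. It says that a class in the Adams $E_2$-term of $K(\Z/2,m)$ of small filtration dies after a small increase of $m$, unless its internal degree is highly divisible by $2$. Together with a vanishing line, this removes every obstruction in Theorem \ref{thm:hopf} except the Kervaire class $h_{s-1}^2$, which dies at $m\approx2^{s-2}$. The resulting homotopy class cannot be carried by cells of at most half its dimension, and a lifting argument turns this fact into a manifold.

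Section \ref{sec:prelim} fixes notation and proves the lifting lemma. Section \ref{sec:EM} contains the vanishing results. The three theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:appl} treats embeddings and gauge groups.

\section{Preliminaries}\label{sec:prelim}

Homology and cohomology have $\F$ coefficients unless others are shown. The groups $\pi^s_*$ are reduced, $S$ is the sphere spectrum, and $v(d)$ is the $2$-adic valuation of $d$. The Steenrod algebra $A$ has dual $A_*=\F[\xi_1,\xi_2,\ldots]$, with $\Delta\xi_k=\sum_i\xi_{k-i}^{2^i}\otimes\xi_i$. Homology is a left $A_*$-comodule by dualizing the action on cohomology. We abbreviate $\Ext^{t,d}_{A_*}(\F,N)$ to $\Ext^{t,d}(N)$, where $d$ is the internal degree, and $\Ext^{t,d}(H_*X)$ to $\Ext^{t,d}(X)$.

\subsection{Adams towers}

Let $I$ be the fibre of $S\to H\F$. For a spectrum $X$ put $X\tw t=X\tw{t,\infty}=I^{\wedge t}\wedge X$, and let $X\tw{t,u}$ be the cofibre of $X\tw u\to X\tw t$. If $u\geq t+2$, an element $y\in\pi_qX\tw{t,u}$ has a \emph{leading term} $[y]\in\Ext^{t,q+t}(X)$. The leading terms of elements of $\pi_qX\tw{t,t+3}$ are exactly the $d_2$-cycles. Subtracting a $d_1$-boundary shows that, for $t\geq1$,
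\begin{equation}\label{eq:lift}
\text{if $[y]=0$, the image of $y$ in $\pi_qX\tw{t-1,u}$ lifts to $\pi_qX\tw{t+1,u}$.}
\end{equation}

\begin{lemma}[{\cite{Adams}; see \cite[Section 3.4]{Ravenel}}]\label{lem:Adams}
The group $\Ext^1(\F)$ has basis $h_a=[\xi_1^{2^a}]$, $a\geq0$, with $h_a$ of internal degree $2^a$. The group $\Ext^2(\F)$ has basis $h_ah_b$, with $a\leq b$ and $b\neq a+1$. For $s\geq4$, $d_2h_s=h_0h_{s-1}^2\neq0$.
\end{lemma}

\subsection{Some homotopy theory of Eilenberg--MacLane spaces}

For $m\geq1$ let $K_m=K(\Z/2,m)$ and $\K_m=\Sigma^{-m}\Sigma^\infty K_m$, with bottom cell $\epsilon\colon S\to\K_m$ and fundamental class $\iota\in H^0\K_m$. The maps $\Sigma K_m\to K_{m+1}$ give \emph{structure maps} $\K_m\to\K_{m+1}$, and we give an element and its images under them the same name. The operation $\Sq^1\colon K_m\to K_{m+1}$ gives maps $\beta\colon\K_m\to\Sigma\K_{m+1}$, which commute with the structure maps up to homotopy.

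Put $G_m=A\iota\subset H^*\K_m$. By Serre's computation, $G_m$ is the quotient of $A$ by the operations of excess greater than $m$, and it generates $H^*K_m$ as an algebra. The kernel of $G_i\to G_{i-1}$ consists of the squares $(\theta\iota)^2$, and so is generated by $\iota^2=\Sq^i\iota$. Hence
\begin{equation}\label{eq:pres}
G_m=A\Big/\sum_{i>m}A\Sq^i .
\end{equation}
By the formula for excess in the Milnor basis \cite{Kraines}, the dual of $G_m$ is the subcomodule
\[F_m=\operatorname{span}\{\xi_1^{r_1}\xi_2^{r_2}\cdots\mid r_1+r_2+\cdots\leq m\}\subset A_* .\]
The cohomology suspension kills products, so $H^*\K_{m+1}\to H^*\K_m$ has image $G_m$. Dually, we have a sequence of comodule maps
\begin{equation}\label{eq:inter}
H_*\K_m\to F_m\to H_*\K_{m+1}\to F_{m+1}\to\cdots
\end{equation}
whose two-fold composites are the structure maps and the inclusions.

If $W$ is a $(q-1)$-connected space, $q\geq3$, and $G=H_q(W;\Z)$, the metastable EHP sequence \cite[Section 1]{Milgram} gives a natural exact sequence
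\begin{equation}\label{eq:EHP}
\pi_{2q}W\to\pi^s_{2q}W\xrightarrow{\ H\ }\frac{G\otimes G}{\langle a\otimes b-(-1)^qb\otimes a\rangle}\to\pi_{2q-1}W .
\end{equation}
In particular $\pi_q\K_q=\pi^s_{2q}K_q\cong\Z/2$. In the mapping cone of the generator, $\Sq^{q+1}\iota\neq0$ \cite[Section 1]{Brown}. For $m\leq q$ write $\Psi\colon\pi_q\K_m\to\pi_q\K_q$ for the structure homomorphism, so that $\Psi_x=\Psi\circ x_*$.

\begin{lemma}\label{lem:Psi}
Let $m\leq q$ and $q\geq3$.
\begin{enumerate}
\item If $x\in H^m(X)$, then $\Psi_x$ vanishes on the stable class of every map $S^{2q}\to\Sigma^{q-m}X$.
\item $\Psi$ vanishes on elements of Adams filtration at least $2$. If $q=2^s-1$, it is non-zero on every element with leading term $\epsilon_*h_s$.
\item If $\gamma\in\pi_q\K_m$ has positive filtration and $\Psi(\gamma)=0$, then $\gamma$ has filtration at least $2$ in $\K_{m+1}$.
\end{enumerate}
\end{lemma}

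\begin{proof}
Part (1) holds because $\pi_{2q}K_q=0$. If $\gamma\in\pi_q\K_m$ has positive filtration, its leading term in $\Ext^1$ is the class of the extension
\[0\to\Sigma^{q+1}\F\to H^*(\K_m\cup_\gamma e^{q+1})\to H^*\K_m\to0 .\]
By comparison with $\K_q$, we have $\Psi(\gamma)\neq0$ if and only if $\Sq^{q+1}\iota\neq0$ in the middle term. This gives (2). If $\Psi(\gamma)=0$, then $\iota$ is killed there by every $\Sq^i$ with $i>m$, and the extension splits over $G_m$ by (\ref{eq:pres}). Its pullback to $H^*\K_{m+1}$ therefore splits, which gives (3).
\end{proof}

\begin{lemma}\label{lem:St}
For each $l\geq1$ there are an integer $1\leq b<2^{l+1}$, a connective spectrum $Z$ whose homotopy groups are finite $2$-groups, and a factorization $S\to Z\to\K_b$ of $\epsilon$, such that
\[\Ext^{t,d}(Z\wedge\K_m)=0\quad\text{for all $m$ and all $d<2^lt$.}\]
\end{lemma}

\begin{proof}
We use the Steinberg summand $L(l)$ of $\Sigma^\infty B(\Z/2)^l$ of Mitchell and Priddy \cite{MP}. Its lowest homology lies in degree $b=2^{l+1}-2-l$. Its cohomology is free over the sub-Hopf algebra $B=A(l-1)$ generated by the $\Sq^i$ with $i<2^l$ \cite{Welcher,Mitchell}. Put $Z=\Sigma^{-b}L(l)$. Some class in $H^bB(\Z/2)^l$ is non-zero on a bottom cell of $L(l)$, and the map to $K_b$ that represents it gives the factorization.

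The module $N=H^*Z\otimes H^*\K_m$ is free over $B$, so $A\otimes_BN$ is free over $A$. Under the isomorphism $A\otimes_BN\cong(A/\!/B)\otimes N$, the kernel of the action map to $N$ is $\overline{A/\!/B}\otimes N$, where the bar denotes the part of positive degree. This kernel is again free over $B$, and it begins $2^l$ degrees higher than $N$. Iterating gives a free resolution of $N$ whose $t$-th term lies in degrees at least $2^lt$.
\end{proof}

\subsection{A lifting method}

A map is called $r$-connected if its relative homotopy groups vanish through degree $r$.

\begin{lemma}\label{lem:half}
Let $Y\to X$ be an $r$-connected map of simply-connected CW-complexes of finite type, where $r\geq2$ and $2r\geq n$. Let $\psi\colon\pi^s_nX\to\Z/2$ be a non-zero homomorphism that vanishes on the image of $\pi^s_nY$. Then there is an $r$-connected map $X'\to X$, with $X'$ of finite type, such that the composite $\pi^s_nX'\to\Z/2$ is non-zero but vanishes on the kernel of the Hurewicz map $\pi^s_nX'\to H_n(X';\Z)$.
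\end{lemma}

\begin{proof}
Take the Moore--Postnikov tower $X=X_r\leftarrow X_{r+1}\leftarrow\cdots$, in which $Y\to X_d$ is $d$-connected and $X_d$ is the homotopy fibre of a map $X_{d-1}\to K(\pi_d(X,Y),d)$. For large $d$ the map $\pi^s_nY\to\pi^s_nX_d$ is onto. So there is $d>r$ such that $\psi$ is non-zero on $\pi^s_nX_{d-1}$ and zero on $\pi^s_nX_d$. Put $X'=X_{d-1}$ and $E=X_d$. It suffices to show that an element of $\pi^s_nX'$ with zero Hurewicz image lifts to $\pi^s_nE$.

Write $E$ as the space of pairs $(b,\lambda)$, where $b\in X'$ and $\lambda$ is a path in $K=K(\pi,d)$ from the base point to the image of $b$; here $\pi=\pi_d(X,Y)$. Let $C$ be the mapping cylinder of $E\to X'$. The formula $(b,\lambda,t)\mapsto(b,\lambda(t))$ defines a map of pairs
\[(C,E)\to(X'\times K,X'\times *)\]
over $X'$. On fibres it induces the homology suspension $\widetilde H_{i-1}(\Omega K;\Z)\to\widetilde H_i(K;\Z)$, which is bijective for $i\leq2d-2$ and onto for $i=2d-1$. By the Serre spectral sequence the same holds for the map of pairs. The map $\Sigma^\infty K\to\Sigma^dH\pi$ is at least as highly connected. Hence
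\[\Sigma^\infty(C/E)\to X'_+\wedge\Sigma^dH\pi\]
is an isomorphism on $\pi_i$ for $i\leq2d-2$, and in particular for $i=n$. The target is an $H\Z$-module, so the composite map from $\Sigma^\infty X'$ factors through $H\Z\wedge X'$. An element with zero Hurewicz image therefore vanishes in $\pi^s_n(C/E)$, and so lifts to $\pi^s_nE$.
\end{proof}

\section{Stable Homotopy of Eilenberg--MacLane Spaces}\label{sec:EM}

\begin{proposition}\label{prop:alg}
Let $t\geq0$ and $d>0$. The map $\Ext^{t,d}(\K_m)\to\Ext^{t,d}(\K_{m+k})$ is zero whenever
\[k\geq1+t(2^{v(d)+1}-1).\]
\end{proposition}

\begin{proof}
By (\ref{eq:inter}) it suffices to prove, for all $m\geq0$, that
\begin{equation}\label{eq:alg}
\Ext^{t,d}(F_m)\to\Ext^{t,d}(F_{m+k})\text{ is zero for }k=t(2^{v(d)+1}-1).
\end{equation}
Let $P_*=\F[\xi_1^2,\xi_2^2,\ldots]$ and $E_*=A_*/\!/P_*$. The Cartan--Eilenberg spectral sequence \cite[A1.3.14]{Ravenel}
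\[E_2^{p,u}=\Ext^p_{P_*}\big(\F,\Ext^u_{E_*}(\F,F_m)\big)\Longrightarrow\Ext^{p+u}(F_m)\]
is natural in $m$. The Hopf algebra $E_*$ is exterior on primitive generators, and it coacts on $A_*$ by $\xi_i\mapsto1\otimes\xi_i+\xi_i\otimes1$. So the inner group is the cohomology of the Koszul complex
\[F_m\otimes\F[y_1,y_2,\ldots],\qquad\delta=\sum_iy_i\,\frac{\partial}{\partial\xi_i},\]
where $u$ counts the factors $y_i$. With $A_*$ in place of $F_m$, this is a tensor product of one-variable complexes, and its cohomology is $P_*$, concentrated in $u=0$. The differential lowers the polynomial degree in the $\xi_i$ by exactly one. Hence a cocycle with $u>0$ and coefficients in $F_m$ bounds a cochain with coefficients in $F_{m+1}$.

It follows that $F_m\to F_{m+1}$ induces zero on $E_2^{p,u}$ for $u>0$. On $\Ext^t$ it therefore raises the filtration $p$ as long as $p<t$. After $t$ steps, the image of $\Ext^{t,d}(F_m)$ in $\Ext^{t,d}(F_{m+t})$ is contained in the image of the edge map from
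\[\Ext^{t,d}_{P_*}(\F,F_{m+t}\cap P_*).\]
If $d$ is odd this group is zero, which proves (\ref{eq:alg}) for $v(d)=0$. If $d$ is even, the squaring isomorphism $A_*\to P_*$ identifies it with $\Ext^{t,d/2}(F_{\lfloor(m+t)/2\rfloor})$, compatibly with inclusions. By induction on $v(d)$, it is killed by increasing $m+t$ by a further $2t(2^{v(d)}-1)$. The total increase is $t(2^{v(d)+1}-1)$.
\end{proof}

For the rest of this section fix $s\geq4$, and put $q=2^s-1$ and $j=j(s)$.

\begin{proposition}\label{prop:van}
For $t_0\in\{3,4\}$ and every $m\geq1$, the map
\[\pi_{q-1}\K_m\tw{t_0}\to\pi_{q-1}\K_{m+j}\tw{t_0-1}\]
is zero. In particular, an element of $\pi_{q-1}\K_m$ of Adams filtration at least $3$ vanishes in $\pi_{q-1}\K_{m+j}$.
\end{proposition}

\begin{proof}
Put $a=\lceil s/3\rceil$ and $T=2^a$, and let $\omega\in\pi_{q-1}\K_m\tw{t_0}$. A leading term of filtration $t$ in this stem has internal degree $2^s+t-2$, whose valuation is $v(t-2)$ for $3\leq t<T$. By Proposition \ref{prop:alg}, increasing $m$ by $t\cdot2^{v(t-2)+1}$ kills it. Then (\ref{eq:lift}) replaces the element by one of filtration $t+1$ with the same image at level $t-1$. We do this for $t=t_0,\ldots,T-1$ in turn. We obtain $m'\geq m$ such that the image of $\omega$ in $\pi_{q-1}\K_{m'}\tw{t_0-1}$ lifts to $\pi_{q-1}\K_{m'}\tw T$, where
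\[m'-m\leq2T\sum_{i=1}^{T-1}2^{v(i)}=a\cdot4^a .\]

Now take $Z$ and $b$ from Lemma \ref{lem:St} with $l=s-a+1$, and put $V=Z\wedge\K_{m'}$. For $t\geq T$ we have $(2^l-1)t\geq2^s$, so $\Ext^{t,q-1+t}(V)=0$. By (\ref{eq:lift}), the image of $\omega$ in $\pi_{q-1}V\tw{t_0-1}$ lifts to every level of the tower. The spectrum $V\tw{t_0-1}$ is connective and its homotopy groups are finite $2$-groups, so this image is zero by convergence of the Adams spectral sequence.

The cup product $K_b\wedge K_{m'}\to K_{b+m'}$ factors the structure map as
\[\K_{m'}\to Z\wedge\K_{m'}\to\K_b\wedge\K_{m'}\to\K_{m'+b}.\]
So $\omega$ vanishes in $\pi_{q-1}\K_{m'+b}\tw{t_0-1}$. Finally,
\[m'+b-m\leq a\cdot4^a+2^{s-a+2}\leq4(a+1)2^{2s/3}\leq4s\cdot2^{2s/3}.\qedhere\]
\end{proof}

This argument says nothing in filtration $2$, where the internal degree is $2^s$. The class we need there is handled directly.

\begin{lemma}\label{lem:Kerv}
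The image of $h_{s-1}^2$ in $\Ext^{2,2^s}(F_m)$ is zero if and only if $m\geq2^{s-2}$.
\end{lemma}

\begin{proof}
In the cobar complex of $F_1$ we have
\begin{align*}
d\big([\xi_1]\xi_2\big)&=[\xi_1|\xi_2]1+[\xi_1|\xi_1^2]\xi_1,\\
d\big([\xi_2+\xi_1^3]\xi_1\big)&=[\xi_1|\xi_1^2]\xi_1+[\xi_2+\xi_1^3|\xi_1]1,\\
d\big([\xi_1\xi_2]1\big)&=[\xi_1|\xi_2]1+[\xi_2+\xi_1^3|\xi_1]1+[\xi_1^2|\xi_1^2]1 .
\end{align*}
The sum is $[\xi_1^2|\xi_1^2]1$. Raising every entry to the power $2^{s-2}$ shows that $h_{s-1}^2$ vanishes in $\Ext(F_{2^{s-2}})$.

For the converse put $N=2^{s-1}$. For $1\leq i\leq N/2$, the Adem relation writes $\Sq^{2i}\Sq^{2N-2i}$ as $\Sq^{2N-i}\Sq^i$ plus terms $\Sq^{2N-c}\Sq^c$ with $1\leq c<i$. The term $\Sq^{2N}$ does not occur because it is indecomposable. Solving this triangular system gives a relation
\[\Sq^N\Sq^N+\Sq^{3N/2}\Sq^{N/2}+\sum_{1\leq i<N/2}c_i\Sq^{2i}\Sq^{2N-2i}=0,\qquad c_i\in\F.\]
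Write it as $\sum\theta'\theta''=0$. If $m<N/2$, each right-hand factor $\theta''$ kills $\iota\in G_m$. Then $\sum[\theta'|\theta'']\iota$ is a cycle in the bar complex of $G_m$, and the cocycle $[\xi_1^N|\xi_1^N]1$ takes the value $1$ on it.
\end{proof}

\begin{proposition}\label{prop:alpha}
There are elements $\alpha\in\pi_q\K_{j+1}$ with $\Psi(\alpha)=1$ and $z\in\pi_{q-1}S\tw{2,4}$ with $[z]=h_{s-1}^2$, such that $\beta\alpha$ and $\epsilon_*z$ have the same image in $\pi_{q-1}\K_{j+2}\tw{0,3}$.
\end{proposition}

\begin{proof}
Let $P=\Sigma^{-1}\Sigma^\infty\R P^2$, with cofibre sequence $S\xrightarrow{\epsilon}P\xrightarrow{p}\Sigma S$. The inclusion $\R P^2\subset\R P^\infty$ gives $f\colon P\to\K_1$ with $f\epsilon=\epsilon$ and $\beta f=(\Sigma\epsilon)p$. The kernel of $\epsilon_*\colon\Ext(S)\to\Ext(P)$ consists of the multiples of $h_0$. By Lemma \ref{lem:Adams}, $\epsilon_*h_s$ is therefore a non-zero $d_2$-cycle. Choose $y\in\pi_qP\tw{1,4}$ with $[y]=\epsilon_*h_s$.

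The boundary of $f_*y$ lies in $\pi_{q-1}\K_1\tw4$, and it vanishes in $\pi_{q-1}\K_{j+1}\tw3$ by Proposition \ref{prop:van}. So the image of $y$ in $\pi_q\K_{j+1}\tw{1,3}$ lifts to $\pi_q\K_{j+1}\tw1$. Let $\alpha\in\pi_q\K_{j+1}$ be the image of a lift. Then $\Psi(\alpha)=1$ by Lemma \ref{lem:Psi} (2), and $\beta\alpha$ agrees with $\epsilon_*p_*y$ in $\pi_{q-1}\K_{j+2}\tw{0,3}$.

Since $S$ and $P$ have no homology above degree $1$, for both spectra the map from level $\tw{1,4}$ to level $\tw{0,4}$ is an isomorphism on $\pi_{q-1}$ and $\pi_q$. As $\Ext^{1,2^s-1}(\F)=0$, it follows from (\ref{eq:lift}) that $p_*y$ lifts to some $z\in\pi_{q-1}S\tw{2,4}$. By Lemma \ref{lem:Adams}, $[z]$ is $0$ or $h_{s-1}^2$.

Suppose that $[z]=0$. Then $p_*y$ lifts to $\pi_{q-1}S\tw{3,4}$. The map $p_*\colon\pi_qP\tw{3,4}\to\pi_{q-1}S\tw{3,4}$ is onto because $p$ is onto in homology. So we can alter $y$, keeping $[y]$, to make $p_*y=0$. Then $y=\epsilon_*w$ for some $w\in\pi_qS\tw{1,4}$, and necessarily $[w]=h_s$. This contradicts $d_2h_s\neq0$.
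\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:conv} and \ref{thm:hopf}}\label{sec:proofs}

Until the proof of Theorem \ref{thm:conv}, let $s\geq27$, $q=2^s-1$ and $j=j(s)$, and let $\alpha$ and $z$ be as in Proposition \ref{prop:alpha}.

\begin{proposition}\label{prop:X}
Let $2^{s-2}+j<m\leq q$, and let $X$ be the mapping cone of $\Sq^1\colon K_{m-1}\to K_m$. Then $X$ is $(m-1)$-connected, $H_m(X;\Z)\cong\Z/4$, and $\Psi_x$ is non-zero on $\pi^s_{m+q}X$, where $x$ generates $H^m(X)$.
\end{proposition}

\begin{proof}
The connectivity is clear. Since $H_m(K_{m-1};\Z)=0$, the group $H_m(X;\Z)$ has order $4$. Since $\Sq^1\iota\neq0$ in $K_{m-1}$, the group $H^m(X)$ is one-dimensional, generated by $x\colon X\to\Sigma K_{m-1}\to K_m$. Hence $H_m(X;\Z)$ is cyclic.

Put $m_0=2^{s-2}+1$, so that $m_0\geq j+2$. By Lemma \ref{lem:Kerv} and (\ref{eq:inter}), $[\epsilon_*z]=0$ in $\Ext(\K_{m_0})$. By (\ref{eq:lift}), $\epsilon_*z$ vanishes in $\pi_{q-1}\K_{m_0}\tw{0,3}$, so $\beta\alpha$ has filtration at least $3$ in $\K_{m_0}$. By Proposition \ref{prop:van}, $\beta\alpha=0$ in $\pi_{q-1}\K_m$. In other words, $\alpha\in\pi^s_{m-1+q}K_{m-1}$ is killed by the map induced by $\Sq^1$. It is therefore the boundary of an element of $\pi^s_{m+q}X$, on which $\Psi_x$ takes the value $\Psi(\alpha)=1$.
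\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
The class $x$ of Proposition \ref{prop:X} lifts to a map $X\to K(\Z/4,m)$. This proves the first assertion.

Suppose the second fails for some $m\leq2^{s-2}-8$. Reducing mod $2$ gives $\alpha'\in\pi_q\K_m$ with $\Psi(\alpha')=1$ and $\beta\alpha'=0$. Since $j+1\leq2^{s-2}-8$, we may increase $m$ and assume $m\geq j+1$. Put $\gamma=\alpha-\alpha'$, so that $\Psi(\gamma)=0$ and $\beta\gamma=\beta\alpha$.

By Proposition \ref{prop:alg} with $t=0$, the element $\gamma$ has positive filtration in $\K_{m+1}$. By Lemma \ref{lem:Psi} (3) it has filtration at least $2$ in $\K_{m+2}$. Its leading term in $\Ext^2$ has odd internal degree $2^s+1$, so by Proposition \ref{prop:alg} it has filtration at least $3$ in $\K_{m+5}$.

Hence $\beta\alpha$, and with it $\epsilon_*z$, vanishes in $\pi_{q-1}\K_{m+6}\tw{0,3}$. This means that $\epsilon_*h_{s-1}^2$ lies in the image of $d_2$ on $\Ext^{0,q}(\K_{m+6})$. That group maps to zero in $\Ext(\K_{m+7})$. So $h_{s-1}^2$ vanishes in $\Ext(\K_{m+7})$, and hence in $\Ext(F_{m+7})$. As $m+7<2^{s-2}$, this contradicts Lemma \ref{lem:Kerv}.
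\end{proof}

We next show that the element found in Proposition \ref{prop:X} needs cells of high dimension.

\begin{proposition}\label{prop:low}
Let $m\leq q$, and let $Y$ be a finite $(m-1)$-connected complex of dimension at most $m+3\cdot2^{s-3}$. Suppose that $H^m(Y)\cong\F$ is generated by a class $x$ with $\Sq^1x=0$. Then $\Psi_x$ vanishes on $\pi^s_{m+q}Y$.
\end{proposition}

\begin{proof}
Let $U=\Sigma^{-m}\Sigma^\infty Y$, let $\epsilon\colon S\to U$ be non-zero in homology, and let $Q=H_*U/H_0U$. The comodule $Q$ is concentrated in degrees $1\leq i\leq3\cdot2^{s-3}$, and filtering it by degree gives trivial comodules as quotients.

Suppose $\gamma\in\pi_qU$ has $\Psi_x(\gamma)\neq0$. Since $H_qU=0$, Lemma \ref{lem:Psi} (2) shows that $\gamma$ has filtration exactly $1$. No number $2^s-i$ in the given range is a power of $2$, so $\Ext^{1,2^s}(Q)=0$. The leading term of $\gamma$ is thus $\epsilon_*h_s$, and
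\[\epsilon_*(h_0h_{s-1}^2)=d_2(\epsilon_*h_s)=0 .\]
Therefore the connecting map $\partial\colon\Ext^{2,2^s+1}(Q)\to\Ext^{3,2^s+1}(\F)$ is non-zero.

For $2\leq i\leq3\cdot2^{s-3}$ we have $2^{s-1}+2^{s-3}<2^s+1-i<2^s$, and $\Ext^2(\F)$ vanishes in these degrees by Lemma \ref{lem:Adams}. So every element of $\Ext^{2,2^s+1}(Q)$ comes from the subcomodule $Q_1$ of degree $1$. But $H_0U\oplus H_1U$ is a trivial comodule because $\Sq^1x=0$. Hence $\partial=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Note that $n=m+q\geq2m+3$. Take $X$ and $x$ from Proposition \ref{prop:X}, with a CW-structure of finite type, and let $Y$ be the skeleton of dimension $r=\lceil n/2\rceil$. Then $r\geq m+2$ and
\[r-m=\Big\lceil\frac{2^s-1-m}{2}\Big\rceil\leq3\cdot2^{s-3}.\]
By Proposition \ref{prop:low}, $\Psi_x$ vanishes on the image of $\pi^s_nY$. Lemma \ref{lem:half} gives an $r$-connected map $X'\to X$ such that $\Psi_x$ is non-zero on $\pi^s_nX'$ but vanishes on all elements with zero integral Hurewicz image. Here and below $x$ also denotes its pullbacks.

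By the Pontryagin--Thom construction there are a closed framed $n$-manifold $M$, with stable fundamental class $[M]\in\pi^s_nM$, and a map $g\colon M\to X'$ such that $\Psi_x(g_*[M])=1$. By framed surgery below the middle dimension \cite[Theorem 1.2]{Wall}, we may assume that $g$ is $\lfloor n/2\rfloor$-connected. Then $M$ is $(m-1)$-connected and $H_m(M;\Z)\cong\Z/4$.

A $\pi$-manifold is parallelizable if $n$ is even and its Euler characteristic is zero, or if $n$ is odd and $\sum_{i<n/2}\dim H_i(M)$ is even \cite{BK}. The Euler characteristic of a $\pi$-manifold is always even. So we can make $M$ parallelizable by connected sums with copies of $S^{m+1}\times S^{n-m-1}$ or $S^{m+2}\times S^{n-m-2}$. These are framed surgeries on trivial spheres, and they change neither $g_*[M]$, nor the connectivity, nor $H_m(M;\Z)$.

Suppose that $\sigma(M)\leq n-2m=q-m$. Then there is a map $S^{2q}\to\Sigma^{q-m}M$ of degree one; let $\gamma\in\pi^s_nM$ be its stable class. By Lemma \ref{lem:Psi} (1), $\Psi_x(g_*\gamma)=0$. The element $g_*([M]-\gamma)$ has zero integral Hurewicz image, so $\Psi_x$ vanishes on it as well. This contradicts $\Psi_x(g_*[M])=1$. Together with (\ref{eq:Fr}), we get $\sigma(M)=n-2m+1$.

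For $m=2^{s-2}+j+1$ we have $n=5\cdot2^{s-2}+j$ and $\sigma(M)=3\cdot2^{s-2}-j-1$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
In both parts $n\geq4m+3$. Put $q=n-m$ and $W=\Sigma^{n-2m}M$, so that $q$ is odd and $W$ is a $(q-1)$-connected suspension. A stable framing of $M$ gives $[M]\in\pi^s_nM=\pi^s_{2q}W$. Since $\sigma(M)>n-2m$, we have $H[M]\neq0$ in (\ref{eq:EHP}).

Write $H_q(W;\Z)=\bigoplus_iC_i$ with the $C_i$ cyclic. Adding the corresponding maps $W\to K(C_i,q)$ by the suspension coordinate gives a map $W\to\bigvee_iK(C_i,q)$ that is an isomorphism on $H_q(-;\Z)$. By naturality of $H$, the image of $[M]$ in some $\pi^s_{2q}K(C_i,q)$ is non-zero. By (\ref{eq:EHP}) this group is $C_i/2$, and reduction mod $2$ maps it isomorphically to $\pi^s_{2q}K_q$. Hence there is $x\in H^m(M)$ such that $\gamma=x_*[M]\in\pi_q\K_m$ has $\Psi(\gamma)=1$.

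(1) Put $d=q+1$. Applying Proposition \ref{prop:alg} with $t=0$ and then $t=1$ shows that $\gamma$ has filtration at least $2$ in $\K_{m+1+2^{v(d)+1}}$. By Lemma \ref{lem:Psi} (2) this forces $m+1+2^{v(d)+1}\geq d$. If $d$ is not a power of $2$, then $2^{v(d)+1}\leq2d/3$. So $d\leq3m+3$ and $n\leq4m+2$, contrary to hypothesis.

(2) By (1), $q+1=2^s$. The inequalities on $n$ give $s\geq27$ and $m\leq2^{s-2}-8$. If $H_m(M;\Z)$ has no summand $\Z/2$, then $x$ lifts to a map $M\to K(\Z/4,m)$. This contradicts Theorem \ref{thm:hopf}.
\end{proof}

\section{Some Applications}\label{sec:appl}

Let $M=\overline M\cup_\phi e^n$ be a manifold given by Theorem \ref{thm:main}.

\subsection{Euclidean embeddings}

Being parallelizable, $M$ immerses in $\R^{n+1}$ with trivial normal bundle \cite{Hirsch}, and the normal bundle of each of its embeddings is stably trivial.

\begin{proposition}\label{prop:emb}
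Let $k\leq n-2m$, and let $N$ be a closed topological manifold homotopy equivalent to $M$.
\begin{enumerate}
\item $N\times\R^k$ is not homeomorphic to an open subset of $\R^{n+k}$.
\item If $N$ is smooth, no smooth embedding of $N$ in $\R^{n+k}$ has a fibre homotopically trivial normal sphere bundle.
\end{enumerate}
\end{proposition}

\begin{proof}
In either case, collapsing the complement of the open set or of a tubular neighbourhood would give a map $S^{n+k}\to\Sigma^k(N_+)$ of degree $\pm1$. Composing with $\Sigma^k(N_+)\to\Sigma^kN\simeq\Sigma^kM$ would give $\sigma(M)\leq k$.
\end{proof}

Corollary \ref{cor:emb} follows by taking $m$ minimal and $s$ large. The obstruction depends only on the homotopy type of $M$. It thus differs in kind from the non-trivial normal bundles of exotic spheres found by Hsiang, Levine and Szczarba \cite{HLS}, which come from the smooth structure.

\subsection{Gauge groups}

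For a topological group $G$, the based gauge group of the trivial $G$-bundle over $M$ is $\mathcal G_*(M)=\mathrm{Map}_*(M,G)$. A splitting of the top cell decomposes its iterated loop spaces for all $G$ at once, as in \cite{ST}. The number of loopings this requires can grow like $3n/5$.

\begin{proposition}
Let $k\geq1$. The restriction map $\Omega^{k-1}\mathcal G_*(M)\to\Omega^{k-1}\mathcal G_*(\overline M)$ has a homotopy section for every topological group $G$ of CW type if and only if $k\geq n-2m+1$.
\end{proposition}

\begin{proof}
The map is equivalent to $\mathrm{Map}_*(\Sigma^kM,BG)\to\mathrm{Map}_*(\Sigma^k\overline M,BG)$. If $k\geq\sigma(M)$, a retraction $\Sigma^kM\to\Sigma^k\overline M$ gives a section. Conversely, choose $G$ with $BG\simeq\Sigma^k\overline M$. A section extends the identity of $\Sigma^k\overline M$ over $\Sigma^kM$, so $\Sigma^k\phi$ is null-homotopic and $k\geq\sigma(M)$.
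\end{proof}

\end{document}
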